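# On the minimal free resolution of general fat points of arbitrary multiplicities in $\mathbb P^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z\subset\mathbb P^n$ be a general union of fat points of multiplicities at most $m$, in characteristic zero. We prove that all the graded Betti numbers of $Z$ are the expected ones as soon as the length of $Z$ is at least $C(m\log 2m)^n$, where $C$ depends only on $n$. This proves a conjecture of Ballico and Idà, with a bound which is optimal in $m$ up to the logarithmic factor.

MSC: 14N05, 13D02

Keywords: minimal free resolution; fat point; symbolic power; maximal rank; degeneration.

## 1. Introduction.

How large must a general union of fat points be before its length dictates its syzygies? The fat point $mP\subset\mathbb P^n$ is the scheme defined by $\mathcal I_P^m$, and its length is $\binom{m+n-1}{n}$. We consider schemes $Z=m_1P_1+\dots+m_rP_r$ with $P_1,\dots,P_r$ general. Such a scheme has the *expected* minimal free resolution if its Hilbert function is maximal and no two consecutive modules of the resolution have a summand in common.

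For simple points this expectation is Lorenzini's Minimal Resolution Conjecture [L]. It holds for $n\le4$ ([G-M], [B-G], [W]) and has counterexamples for $n\ge 6$, $n\neq9$ ([E-P-S-W]). Hirschowitz and Simpson proved it for every $n$ and $r\gg0$ ([H-S]).

For points of bounded multiplicity and $r\gg 0$, the Hilbert function is maximal by the theorem of Alexander and Hirschowitz [A-H]. For fixed large $r$ and equal multiplicities tending to infinity, its leading term is given by the recent work of OpenAI on Nagata's conjecture and Seshadri constants (see [It]).

Much less is known about syzygies. In the plane, Harbourne conjectured that $r>9$ general points of equal multiplicity $m$ have the expected resolution ([Ha]). This is proved for $m\le3$ ([G-M], [I], [G-I]) and in some further cases ([H-H-F], [H-R]). Ballico and Idà treated mixed multiplicities at most $3$ in $\mathbb P^2$. They conjectured that, for all $n$ and $m$, a general union of more than $\alpha_{n,m}$ points of multiplicity at most $m$ in $\mathbb P^n$ has the expected resolution, for a suitable integer $\alpha_{n,m}$ ([B-I], Conjecture 1.3). We prove this conjecture in the following quantitative form, where $R$ is the homogeneous coordinate ring of $\mathbb P^n$.

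**Theorem 1.1.** *For every $n\ge2$ there is a constant $C$ with the following property. Let $Z\subset\mathbb P^n$ be a general union of fat points of multiplicities at most $m$, of length $l\ge C(m\log 2m)^n$. Let $v$ be the least integer with $l\le\binom{v+n}{n}$, and set*
$$\chi_p=\binom{v+n}{n-p}\binom{v+p-1}{p}-l\binom np,\qquad 0\le p\le n .$$
*Then the minimal free resolution of $I_Z$ is $0\to F_{n-1}\to\dots\to F_0\to I_Z\to0$, with*
$$F_p=R(-v-p)^{\max\{0,\chi_p\}}\oplus R(-v-p-1)^{\max\{0,-\chi_{p+1}\}}.$$

Hence one can take $\alpha_{n,m}=\lceil C(m\log2m)^n\rceil$. For equal multiplicities far fewer points are needed: the $m$-th symbolic power of the ideal of $r$ general points has the expected resolution whenever $r\ge n!\,C(\log 2m)^n$.

The factor $m^n$ cannot be lowered. For $m\ge 2$, take two $m$-fold points and enough simple points to reach the length $\binom{2m-2+n}{n}$. The line through the two fat points prevents the Hilbert function from being maximal in degree $2m-2$.

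The proof rests on an interpolation theorem for incomplete linear systems.

**Theorem 1.2.** *For every $n\ge2$ and $\gamma>0$ there is a constant $C$ with the following property. Let $d\ge Cm\log2m$, and let $V$ be any vector space of polynomials of degree at most $d$ in $n$ variables, with $\dim V\ge\gamma d^n$. If $Z\subset\mathbb A^n$ is a general union of fat points of multiplicities at most $m$, then $V\to H^0(\mathcal O_Z)$ has maximal rank.*

We have not been able to remove the logarithm, although we expect it to be unnecessary.

**Conjecture 1.3.** *Theorem 1.1 holds under the assumption $l\ge Cm^n$.*

In both proofs a degeneration splits the problem into independent problems, attached to *cells*, and a fat point lying on a wall between two cells is shared between them. For Theorem 1.2 the cells exchange small pieces of their fat points. Each cell then has schemes of all dyadic sizes in general position, and these make an approximate count exact. For Theorem 1.1 the bundle of $p$-forms splits on each cell, and shared points move conditions from one summand to another.

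Reducible degenerations were applied to fat points in [C-M]. The sharing of a point (Lemma 2.7) is a variant of the differential Horace method ([A-H]; see also [E], [R]). The idea of making small unconstrained schemes out of large ones also comes from [A-H]. Lemma 2.2(i) is Dumnicki's cutting method [D], and passing to initial monomials is standard (see [It]).

We work over an algebraically closed field $K$ of characteristic $0$. For $m=1$ see also Remark 3.3.3.

## 2. Preliminaries and proof of Theorem 1.2.

**Notations 2.1.** Intervals such as $[0,a)$ are intervals of integers, and a *box* is a product of intervals. For a finite set $S\subset\mathbb Z^n$, let $V(S)$ be the span of the Laurent monomials with exponents in $S$.

A *staircase* is a finite subset of $\mathbb N^n$ which is stable under decreasing the coordinates. A staircase $\Sigma$ and a point $P$ define the scheme whose ideal is spanned by the $(x-P)^\alpha$, $\alpha\notin\Sigma$. A *collection* $Z$ is a finite list of staircases. Its length $|Z|$ is the sum of their cardinalities.

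We say that $Z$ is *injective* (resp. *surjective*) on a space $V$ if, when its members are placed at general points, the restriction map from $V$ is injective (resp. surjective). By semicontinuity it is enough to check this for one choice of points, over any extension of $K$. We write "on $S$" for "on $V(S)$". Translating $S$ changes nothing.

**Lemma 2.2.** *The following hold for every $n\ge1$.*

(i) *Let a hyperplane cut $S$ into two parts $S'$ and $S''$. If $Z'$ is injective on $S'$ and $Z''$ is injective on $S''$, then $Z'\cup Z''$ is injective on $S$. The same holds for surjectivity.*

(ii) *Fat points of multiplicities $m_i$ with $\sum m_i^n\le(L/4)^n$ are surjective on a cube of side $L$.*

(iii) *For every finite-dimensional space $V$ of polynomials there is a staircase $\Gamma$ with $|\Gamma|=\dim V$ such that every collection injective on $\Gamma$ is injective on $V$. If $B^\pm$ are staircases and $V(B^-)\subset V\subset V(B^+)$, then $B^-\subset\Gamma\subset B^+$.*

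(iv) *A staircase which fills at least a fraction $\gamma$ of the box $\prod[0,L_i)$ contains $\prod[0,\gamma L_i/n)$.*

**Proof.** (i) Choose an integral affine function $\varphi$ which is negative on $S'$ and positive on $S''$. Move the points of $Z''$ in the torus so that, after rescaling their rows, the entries in column $\alpha$ are multiplied by $t^{-\varphi(\alpha)}$. Multiply column $\alpha$ by $t^{\max\{\varphi(\alpha),0\}}$. At $t=0$ the matrix is block diagonal.

(ii) Round the $m_i$ up and $L$ down to powers of $2$. Taking the sizes in decreasing order, successive bisections of the cube give each point its own cube. Now apply (i).

(iii) Fix a monomial order, and let $\Gamma$ be the set of exponents of the lowest terms of the elements of $V$, expanded at a general point. After a translation, a one-parameter group of diagonal matrices degenerates $V$ to $V(\Gamma)$. Both operations preserve the schemes defined by a given staircase.

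We have $\alpha\notin\Gamma$ if and only if $\partial^\alpha|_V$ is a $K(x)$-linear combination of the $\partial^\beta|_V$ with $\beta<\alpha$. Differentiating such a relation shows that $\Gamma$ is a staircase. The last assertion holds because the $V(B^\pm)$ are invariant under translations.

(iv) If $\beta$ is not in the staircase, each element $\alpha$ of the staircase has $\alpha_i<\beta_i$ for some $i$. Hence $\gamma\le\sum\beta_i/L_i$. ∎

**Notations 2.3.** From now on $n\ge 2$. For an integer $b\ge1$ and real numbers $0<\kappa\le1$, $0\le\theta<1$, set
$$\Sigma(b,\kappa,\theta)=\{(i,J)\in\mathbb N\times\mathbb N^{n-1}:\ |J|<b,\ \ i<\kappa(b-|J|)-\theta\}.$$
We call $b$ its *width* and $\kappa b$ its *thickness*. The row with index $J$ has *level* $\ell=b-|J|$ and contains $\lceil\kappa\ell-\theta\rceil$ elements. There are $\pi(b-\ell)$ rows of level $\ell$, where
$$\pi(j)=\binom{j+n-2}{n-2},\qquad \pi(0)=1,\qquad \pi(j+1)\le(n-1)\pi(j).\tag{1}$$
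The fat point of multiplicity $b$ is $\Sigma(b,1,0)$. We call $\Sigma(b,1/b,0)$ the *disc* of width $b$; it is a fat point of a hyperplane.

**Lemma 2.4.** *Let $B(b)=\prod_{i=0}^{n-2}[0,b+i)$. There are integers $\kappa b\le a^-\le a^+\le\kappa b+2n$ such that $n!$ copies of $\Sigma(b,\kappa,0)$ are injective on $[0,a^-)\times B(b)$ and surjective on $[0,a^+)\times B(b)$. For fat points and for discs, $a^-=a^+$.*

**Proof.** Let $\Delta_k=\{J\in\mathbb N^{k+1}:|J|=b-1\}$. Hyperplanes cut $\Delta_{k-1}\times[0,b+k-1)$ into the $k$ sets
$$\{(J,y):\ J_1+\dots+J_{i-1}\le y-i+1\le J_1+\dots+J_i\},\qquad 1\le i\le k,$$
each unimodularly equivalent to $\Delta_k$. So successive cuts divide $B(b)$ into $(n-1)!$ copies of $\Delta_{n-1}$. Our schemes are preserved by monomial changes of the last $n-1$ variables. By Lemma 2.2(i) it is therefore enough to study $n$ copies of $\Sigma(b,\kappa,0)$ on $[0,a)\times\Delta_{n-1}$.

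Project the $n$ points to $\mathbb A^{n-1}$, and let $z_1,\dots,z_n$ be barycentric coordinates for their images. Our polynomials can be written as $\sum_{J\in\Delta_{n-1}}f_J(x_1)z^J$ with $\deg f_J<a$. The $i$-th scheme requires exactly that each $f_J$ vanish to order $\lceil\kappa(J_i+1)\rceil$ at the first coordinate of the $i$-th point.

By Hermite interpolation we can take for $a^-$ and $a^+$ the minimum and the maximum of $\sum_i\lceil\kappa(J_i+1)\rceil$ on $\Delta_{n-1}$. This sum is $b+n-1$ for a fat point and $n$ for a disc. ∎

**Lemma 2.5.** *For every $\varepsilon>0$ the following holds for all sufficiently large integers $M$. Let $1\le A\le B$ be integers. Let $Z$ be a collection whose members lie in $[0,A)\times[0,B)^{n-1}$ and are all of one of the following three kinds:*

- *fat points;*
- *staircases $\Sigma(b,\kappa,\theta)$ with $B/2\le b\le B$ and $\kappa b\ge M$;*
- *discs.*

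*Set $Q=[0,MA)\times[0,MB)^{n-1}$. Then $Z$ is injective on $Q$ if $|Z|\ge(1+\varepsilon)|Q|$, and surjective on $Q$ if $|Z|\le(1-\varepsilon)|Q|$.*

**Proof.** Fix a small $\varepsilon'>0$ and let $M>\varepsilon'^{-3}$. Divide $Z$ into classes, according to the intervals between consecutive powers of $1+\varepsilon'$ which contain the width and the thickness.

The members of a class contain a common staircase $\Sigma(b',\kappa',0)$ and lie in a common staircase $\Sigma(b'',\kappa'',0)$, with widths and thicknesses correct up to a factor $1+O(\varepsilon')$. For fat points and discs, take the smallest and the largest member. For the second kind, use
$$\Sigma(b-\lceil2/\kappa\rceil,\kappa,0)\subset\Sigma(b,\kappa,\theta)\subset\Sigma(b,\kappa,0),$$
and the fact that $\Sigma(b,\kappa,0)$ increases with its width and its thickness. By Lemma 2.4, any $n!$ members of a class are injective on one fixed box and surjective on another. Both boxes have volume $1+O(\varepsilon')$ times the length of these members.

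For the first two kinds, consider slabs of $Q$ perpendicular to the first axis, and pave them with these boxes. Take a class of length $L$ and thickness about $a$. By Lemma 2.2(i), it is injective on a slab and surjective on a slab, both of volume
$$(1+O(\varepsilon'))L+O(a)(MB)^{n-1}.$$
The sum of the numbers $a$ over all classes is $O(A/\varepsilon'^2)$, so the second terms add up to $O(\varepsilon'|Q|)$. Stacking the slabs proves the assertion.

For discs, use slabs perpendicular to the second axis. The sum of the widths of the classes is $O(B/\varepsilon')$, and the same argument applies. ∎

The next lemma makes this approximate count exact, provided that a bounded number of schemes of each dyadic size is available.

**Lemma 2.6.** *For every $\Lambda\ge2$ there are integers $M$ and $h$ with the following property. Let $\mu$ be a power of $2$. Call a* reserve *any collection made of:*

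- *$h$ discs of width $b$, for each power of two $b$ with $1\le b\le\max\{1,\mu/2\}$;*
- *$h$ staircases $\Sigma(b,\kappa,\theta)$ with $\mu\le b<2\mu$ and $a\le\kappa b<2a$, for each power of two $a$ with $M\le a\le\mu/2$.*

*Let $\Gamma$ be a staircase with*
$$\textstyle\prod[0,r_i)\subset\Gamma\subset\prod[0,\Lambda r_i),\tag{2}$$
*where all $r_i\ge h\mu$. If $Z$ consists of a reserve and of fat points of multiplicities less than $2\mu$, and if $|Z|=|\Gamma|$, then $Z$ is injective on $\Gamma$.*

**Proof.** We choose, in this order, $\varepsilon$ small, $M\ge1/\varepsilon$ as in Lemma 2.5, $H$ large, and $h$ large.

Attach to each member of $Z$ a box $[0,A)\times[0,B)^{n-1}$ containing it. We take $(A,B)=(2\mu,2\mu)$ for the fat points, $(2a,2\mu)$ for the staircases of the second kind, and $(1,b)$ for the discs. These boxes are nested, and we list $Z$ so that they decrease. Consider a member whose box $D$ is not a point. By the definition of a reserve, the members after it have total length at least $c\,h|D|/M$, where $c=c(n)>0$.

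We prove the following by induction on the length. *A final segment $Z_0$ of the list is injective on every staircase $\Gamma$ with $|\Gamma|=|Z_0|$ which satisfies (2) with $r_i\ge H\delta_i$ for all $i$. Here $\prod[0,\delta_i)$ is the box of the first member of $Z_0$.*

If this box is a point, then $Z_0$ consists of simple points and the assertion is clear. Otherwise $|\Gamma|\ge c\,h\prod\delta_i/M$, so $r_i\ge4H\delta_i$ for some $i$. Set
$$\Gamma'=\Gamma\cap\{\alpha_i\ge r_i/2\},\qquad\Gamma''=\Gamma\cap\{\alpha_i\ge r_i/4\},\qquad \varrho=\textstyle\prod_j r_j .$$
Then $|\Gamma''|-|\Gamma'|\ge \varrho/5$. Hence there is an initial segment $Z'$ of $Z_0$ with
$$|\Gamma'|+\varrho/20\le|Z'|\le|\Gamma''|-\varrho/20.$$

Pave $\mathbb N^n$ with translates of $Q=\prod[0,M\delta_j)$. On each diagonal of the paving, at most one box meets $\Gamma$ without being contained in it. So the boxes which meet $\Gamma'$ without being contained in it have total volume $O(\Lambda^nM\varrho/H)$. The same holds for $\Gamma''$.

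Divide $Z'$ into batches, each of a single kind and of length between $(1+\varepsilon)|Q|$ and $(1+2\varepsilon)|Q|$, leaving at most three incomplete batches. There are at least as many complete batches as boxes meeting $\Gamma'$. By Lemmas 2.5 and 2.2(i), $Z'$ is injective on $\Gamma'$. Using batches of length between $(1-2\varepsilon)|Q|$ and $(1-\varepsilon)|Q|$, we see in the same way that $Z'$ is surjective on $\Gamma''$.

Let $V'\subset V(\Gamma)$ be the subspace vanishing on $Z'$, placed at general points. It has dimension $|Z_0|-|Z'|$. Take a monomial order which compares $\alpha_i$ first, and let $S$ be the set of exponents of the lowest terms of $V'$. The injectivity and surjectivity just proved give
$$\Gamma\setminus\Gamma''\subset S\subset\Gamma\setminus\Gamma'.$$
The space $V'$ degenerates to $V(S)$ under a diagonal group. Applied to $V(S)$, Lemma 2.2(iii) gives a staircase which satisfies (2) with $r_i$ replaced by $r_i/4$. By induction the rest of $Z_0$ is injective on this staircase, hence on $V'$. ∎

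Let $\mathbb K$ be the field of Hahn series over $K$ in a variable $t$, with real exponents. Its valuation is denoted by $\operatorname{val}$.

**Lemma 2.7.** *Let $0<\kappa,\theta<1$, and let $\ell\ge1$ be an integer with $\kappa\ell-\theta\notin\mathbb Z$. Set $e=\lceil\kappa\ell-\theta\rceil$ and*
$$\omega(\xi)=\theta-(1-\kappa)\xi\quad(\xi\le0),\qquad\omega(\xi)=\kappa\xi\quad(\xi\ge1).$$
*Let $c_\xi\in\mathbb K$, $\xi\in\mathbb Z$, satisfy $\operatorname{val}c_\xi\ge\omega(\xi)$. Assume that $\sum P(\xi)c_\xi=0$ for every polynomial $P$ of degree less than $\ell$. Then $\operatorname{val}c_\xi>\omega(\xi)$ for $-e<\xi\le\ell-e$.*

**Proof.** The inequalities $e-1<\kappa\ell-\theta<e$ imply that the values of $\omega$ at these $\ell$ integers are strictly smaller than all its other values. Take for $P$ the Lagrange polynomials of these integers. ∎

Note that $\ell-e=\lceil(1-\kappa)\ell-(1-\theta)\rceil$. In our degenerations, a wall between two cells will carry an irrational number $\theta\in(0,1)$. To *share* a fat point of multiplicity $b$ along the wall will mean to choose $\kappa\in(0,1)$ with $\kappa\ell-\theta\notin\mathbb Z$ for $1\le\ell\le b$, and to give the pieces
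$$\Sigma(b,\kappa,\theta)\quad\text{and}\quad\Sigma(b,1-\kappa,1-\theta)$$
to the first and to the second cell. The total length is preserved.

**Lemma 2.8.** *Consider a tree whose vertices are cells and whose edges are walls. Attach to each cell $X$ an integer $D_X$ which is at least its valence times $C(n)m^n\log2m$. Then any collection of fat points of multiplicities at most $m$ and of length $\sum D_X$ can be distributed so that each $X$ receives length exactly $D_X$. Each point is given to one cell or shared along one edge. Along each edge $O(\log2m)$ points are shared, and at most one if $n=2$.*

**Proof.** As $\kappa$ goes from $0$ to $1$, the staircase $\Sigma(b,\kappa,\theta)$ grows from the empty set to the fat point. Since $\theta$ is irrational, each jump involves a single level $\ell$ and adds $\pi(b-\ell)$ elements. The first jump adds one element. At a jump with $\ell<b$, the rows of level $\ell+1$ are already non-empty. By (1), each jump after the first multiplies the length by at most $n$.

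So for every positive integer $D$ less than the length of the fat point, there is a piece of length between $D/n$ and $D$. For $n=2$ there is one of length exactly $D$.

Fill a leaf of the tree by taking the points one at a time. Let $D>0$ be the length still missing. If the next point has length at most $D$, give it to the leaf. Otherwise $D<m^n$, and we share the point with the neighbouring cell as above. This happens $O(\log2m)$ times. Now remove the leaf and continue. The last cell receives the right length automatically. ∎

**Proof of Theorem 1.2.** Set $k=\lceil C_1\log2m\rceil$ and assume $d\ge C_2km$. We choose first $C_1$ and then $C_2$ large. All other constants, including those denoted by $c>0$, depend only on $n$ and $\gamma$.

*Step 1: reduction to a staircase.* We may assume that $|Z|=\dim V$. If $Z$ is shorter, add simple points. If it is longer, discard points until the excess is less than $m^n$, and enlarge $V$ by polynomials of degree at most $2d$.

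Let $\mu$ be the largest power of $2$ such that at least $k^2$ points have multiplicity in $[\mu,2\mu)$. It exists because $k^2m^n\le(d/C_2)^n$. The points of multiplicity at least $2\mu$ satisfy $\sum m_i^n=O(k^2m^n)$.

By Lemma 2.2(iii) and (iv), we may replace $V$ by a staircase containing a cube of side $cd$. By (ii), the points of multiplicity at least $2\mu$ are surjective on it. Pass to the subspace vanishing on them, and apply (iii) and (iv) again. We are reduced to proving that $Z$ is injective on a staircase $\Gamma$, where
$$[0,cd)^n\subset\Gamma\subset[0,2d]^n,\qquad|Z|=|\Gamma|.$$
All multiplicities are now less than $2\mu$, and at least $k^2$ of them are at least $\mu$.

*Step 2: the cells.* Call the variables $x$, $y$ and $z=(z_1,\dots,z_{n-2})$. Choose general scalars $x_0,\dots,x_{k-1}$ and $y_0,\dots,y_{k-1}$, and extend both sequences with period $k$. Set
$$N_a=\prod_{s<a}(x-x_s),\qquad N'_b=\prod_{s<b}(y-y_s),\qquad f=N_k,\qquad g=N'_k .$$
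Since $\Gamma$ is a staircase, the products $N_aN'_bz^J$ with $(a,b,J)\in\Gamma$ form a basis of $V(\Gamma)$.

Consider the family $f(x)g(y)=tw$, where $w$ is a new variable. Its general fibre is $\mathbb A^n$. Its special fibre has $2k$ components, the *cells*:

- $X_i=\{x=x_i\}$, with coordinates $(y,w,z)$;
- $Y_j=\{y=y_j\}$, with coordinates $(x,w,z)$.

The *walls* are the $X_i\cap Y_j$. Each cell has $k$ walls, and its first coordinate is constant on each of them.

Divide $N_aN'_bz^J$ by $t^q$, where $q=\min\{\lfloor a/k\rfloor,\lfloor b/k\rfloor\}$. With $0\le i,j<k$ and $\beta\ge0$, there are two cases.

- If $(a,b)=(qk+i,\ qk+\beta)$, we obtain $N_i\cdot N'_\beta w^qz^J$. We assign this element to $X_i$.
- If $(a,b)=((q+1)k+\beta,\ qk+j)$, we obtain $fN'_j\cdot N_\beta w^qz^J$. We assign this element to $Y_j$.

The triples $(\beta,q,J)$ which occur for a cell $X$ form a staircase $\Gamma_X$, and the second factors above form a basis of $V(\Gamma_X)$. This space does not depend on the $x_s$ and $y_s$. The staircase $\Gamma_X$ lies between two boxes whose sides are constant multiples of $(d,d/k,d,\dots,d)$.

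Order the cells as $X_0,\dots,X_{k-1},Y_0,\dots,Y_{k-1}$. An element assigned to a cell is divisible by the equations of all the earlier cells. Choose numbers $o_X\in(0,1)$ which decrease in this order and have irrational differences. The wall $X_i\cap Y_j$ carries the number $\theta=o_{X_i}-o_{Y_j}$.

*Step 3: the degeneration.* Suppose that each fat point of $Z$ is either given to one cell, at a point outside the walls, or shared at a point of a wall with $w\ne0$. Suppose also that, for every cell $X$, no non-zero element of $V(\Gamma_X)$ vanishes on the schemes received by $X$. We claim that $Z$ is injective on $\Gamma$.

We shall place the fat points at $\mathbb K$-points of the general fibre. Write a non-zero $F\in V(\Gamma)\otimes\mathbb K$ as
$$F=\sum_X t^{o_X}\sum_s a_s\,s ,$$
where $s$ runs over the elements assigned to $X$. Normalize $F$ so that $\min\operatorname{val}a_s=0$. The residues of the $a_s$ define elements $F_X\in V(\Gamma_X)$ which are not all zero. It is enough to show that, if $F$ vanishes on the fat points, then each $F_X$ vanishes on the schemes received by $X$.

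Near a point of $X$ outside the walls, the equation of $X$ is a multiple of $t$. So $t^{-o_X}F$ reduces to a unit times $F_X$. If such a point carries a fat point, lift it to the general fibre. Then $F_X$ vanishes there to the same order as $F$.

Now consider a fat point of multiplicity $b$, shared with parameter $\kappa$ at the point $(w_0,z_0)$ of $X_i\cap Y_j$. The functions $u=f(x)$, $u'=g(y)/w$ and $\eta=(w-w_0,z-z_0)$ are local coordinates on the total space, and $uu'=t$. Expand
$$F=\sum F_{\xi,J}\,u_\xi\,\eta^J,\qquad F_{\xi,J}\in\mathbb K,$$
where $u_\xi=u^\xi$ for $\xi\ge0$ and $u_\xi=u'^{\,-\xi}$ for $\xi\le0$. By the divisibility noted in Step 2, we have $\operatorname{val}F_{\xi,J}\ge o_{X_i}$ for $\xi\le0$, and $\operatorname{val}F_{\xi,J}\ge o_{Y_j}$ for $\xi\ge1$. The terms of exactly these valuations give the Taylor expansions of a unit times $F_{X_i}$, and of a unit times $uF_{Y_j}$.

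Place the fat point at $u=t^\kappa$, $u'=t^{1-\kappa}$, $\eta=0$. Fix $J$ of level $\ell$, and apply the operators $P(u\partial_u)\partial_\eta^J$ with $\deg P<\ell$. They show that the elements
$$c_\xi=t^{-o_{Y_j}}F_{\xi,J}\,u_\xi(t^\kappa,t^{1-\kappa})$$
satisfy the hypotheses of Lemma 2.7. Hence $F_{X_i}$ vanishes on $\Sigma(b,\kappa,\theta)$ and $F_{Y_j}$ vanishes on $\Sigma(b,1-\kappa,1-\theta)$. Here we use that $u'$ and $u$ are units times $y-y_j$ and $x-x_i$, so that they define the same monomial ideals. The claim is proved.

*Step 4: the distribution.* Let $\Lambda=\Lambda(n,\gamma)$ be the constant obtained in Step 5, and take $M,h$ from Lemma 2.6. A reserve has at most $2h\log_2(2m)$ members.

Set aside the walls of the path $X_0,Y_0,X_1,Y_1,\dots$. Every other wall $X_i\cap Y_j$ is said to *serve* $X_i$ if $i+j$ is even, and $Y_j$ otherwise. Each cell is served by at least $k/2-3$ walls. For $C_1$ large, this exceeds the number of members of a reserve.

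We give each cell a reserve, with its members on distinct walls serving it. Each member is obtained by sharing a point of multiplicity $b'\in[\mu,2\mu)$. Let $\kappa,\theta$ denote the parameters on the side of the served cell. For a member of thickness about $a$, take $\kappa$ slightly larger than $a/b'$. For a disc of width $b$, take $\kappa$ slightly larger than $\theta/(b'-b+1)$; then $\kappa b'-\theta<1$, so the piece is the required disc. The complementary piece goes to the other cell.

So far each cell has received length $O(km^n)$, whereas $|\Gamma_X|\ge cd^n/k\ge cC_2^nkm^n$. Apply Lemma 2.8 to the path and to the remaining points. Each cell $X$ then receives length exactly $|\Gamma_X|$.

*Step 5: conclusion.* Fix a cell $X$. Besides its reserve and some whole fat points, it has received $O(k)$ other pieces. These lie on walls which do not serve it, with $O(\log2m)$ pieces on each wall, and at most one if $n=2$.

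These pieces impose independent conditions on $V(\Gamma_X)$. Indeed, we can move them inside their walls until they are disjoint subschemes of a product of $n$ finite subschemes of $\mathbb A^1$. The first factor has length $km$ and the second has length $m$. The others have length $O(m\log2m)$. Such a product imposes independent conditions on a box contained in $\Gamma_X$.

Put these pieces in general position on their walls. The subspace $V_X$ vanishing on them has dimension at least $|\Gamma_X|/2$. By Lemma 2.2(iii) and (iv), its staircase satisfies (2) for some $\Lambda=\Lambda(n,\gamma)$, with $r_i\ge cd/k\ge h\mu$.

The members of the reserve lie on distinct walls, and $V_X$ does not depend on the first coordinates of these walls. So the members of the reserve, like the whole fat points, are at general points with respect to $V_X$. By Lemma 2.6 no non-zero element of $V_X$ vanishes on them.

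Thus each cell satisfies the hypothesis of Step 3 for a general choice of all the parameters, and the theorem follows. ∎

## 3. Proof of Theorem 1.1.

### 3.1 Reduction to a statement on differential forms.

Set $\Omega^p=\Omega^p_{\mathbb P^n}$. As in [H-S], we study the restriction maps
$$\operatorname{res}_{p,d}:H^0(\Omega^p(d))\to H^0(\Omega^p(d)|_Z).$$

**Proposition 3.1.1.** *There is $C=C(n)$ such that $\operatorname{res}_{p,d}$ has maximal rank for all $0\le p\le n$, all $d\ge Cm\log2m$, and every general union $Z$ of fat points of multiplicities at most $m$.*

For $p=0$ and $p=n$ this is a case of Theorem 1.2. So we fix $1\le p\le n-1$ and set $\rho=\binom np$. In this section all constants depend only on $n$, and $d$ is large.

**Notations 3.1.2.** Let $e_0,\dots,e_n$ be the standard basis of $K^{n+1}$, with coordinates $\zeta_0,\dots,\zeta_n$. Set
$$U=\Big\{\sum\zeta_i=0\Big\},\qquad E=\textstyle\bigwedge^pU,\qquad \Delta=\{\alpha\in\mathbb N^{n+1}:|\alpha|=d\}.$$
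Identify $e_i$ with $dx_i/x_i$. The Koszul complex gives
$$H^0(\Omega^p(d))=\bigoplus_{\alpha\in\Delta}x^\alpha\textstyle\bigwedge^pU_\alpha,\qquad U_\alpha=U\cap\langle e_i:\alpha_i>0\rangle .$$
On the torus we regard these sections as $E$-valued polynomials.

For each $j$, the vectors
$$u_{j,I}=\bigwedge_{i\in I}(e_i-e_j),\qquad I\subset\{0,\dots,n\}\setminus\{j\},\quad|I|=p,$$
form a basis of $E$, which we call the *$j$-th frame*. Its coordinates are the forms $\bigwedge_{i\in I}\zeta_i$. If $\alpha_j>0$, the $u_{j,I}$ with $I\subset\operatorname{supp}\alpha$ form a basis of $\bigwedge^pU_\alpha$.

### 3.2 The cells and their balance.

**Notations 3.2.1.** If $n\ge3$, let $\prec_1,\dots,\prec_N$ be all the total orders on $\{0,\dots,n\}$. Let
$$1/n<\sigma_1<\dots<\sigma_{N-1}<1/2$$
be constants, to be chosen in Lemma 3.2.4. If $n=2$, take $N=1$ and a single order. Set $\sigma_0=0$ and $\sigma_N=1$.

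For $1\le s<N$ choose $a_s\in\frac12+\mathbb Z$ at distance at most $1$ from $\sigma_sd$. Choose numbers $o_{s,j}\in(0,\frac18)$ which have irrational differences and which, for each $s$, increase with $j$ in the order $\prec_s$. A *cell* is a pair $X=(s,j)$, and we set
$$\psi_X(\alpha)=s\alpha_j-(a_1+\dots+a_{s-1})+o_{s,j}.$$

At each $\alpha\in\Delta$ exactly one $\psi_X$ is maximal, and we then write $\alpha\in X$. The index $s$ is determined by the position of $\max_i\alpha_i$ among the $a_s$. The index $j$ is the $\prec_s$-largest one for which $\alpha_j$ is maximal. For $X=(s,j)$ and a $p$-subset $I$ not containing $j$, put
$$S_{X,I}=\{\alpha\in X:\ I\subset\operatorname{supp}\alpha\}.$$
The sections $x^\alpha u_{j,I}$ with $\alpha\in S_{X,I}$, for all $X$ and $I$, form a basis of $H^0(\Omega^p(d))$.

Up to a bounded displacement of its facets, the cell $(s,j)$ is $d$ times the full-dimensional polytope
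$$\{\sigma_{s-1}\le\alpha_j=\max_i\alpha_i\le\sigma_s\}$$
of the standard simplex. We use two kinds of *walls*, both of which are common facets of two such polytopes:

- the *side walls*, between $(1,j)$ and $(1,j')$;
- the *radial walls*, between $(s,j)$ and $(s+1,j)$.

Across a wall we match the index set $I$ with an index set $I'$. On a radial wall $I'=I$. On a side wall $I'$ is the image of $I$ under the transposition $(j\,j')$.

**Lemma 3.2.2.** *Let $n\ge3$. Let $\tau_s$ be the $(n-2)$-dimensional lattice volume of the part $\sigma_{s-1}\le\alpha_0\le\sigma_s$ of the polytope $\{\alpha_0=\alpha_1=\max_i\alpha_i,\ \alpha_2=0\}$ of the standard simplex. Then, for $X=(s,j)$,*
$$|S_{X,I}|=A_X+\tau_sd^{n-2}\,\#\{i\in I:i\prec_sj\}+O(d^{n-3}),$$
*where $A_X$ does not depend on $I$.*

*If $n=2$, the two numbers $|S_{X,I}|$ are equal for two of the three cells, and they differ by at most $1$ for the third.*

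**Proof.** By symmetry, the points whose only maximal coordinate is $\alpha_j$ contribute equally for all $I$.

The points whose maximal coordinates are exactly $\alpha_j$ and $\alpha_i$ occur in $X$ when $i\prec_sj$. By symmetry again, their contribution depends only on whether $i\in I$. If $i\in I$, then $p-1$ of the other coordinates are required to be positive; otherwise $p$ of them are. The difference counts the points with one prescribed coordinate zero and $p-1$ prescribed coordinates positive. It equals $\tau_sd^{n-2}+O(d^{n-3})$.

A point with at least three maximal coordinates distinguishes between the sets $I$ only if it has a zero coordinate. There are $O(d^{n-3})$ such points.

For $n=2$ the only points which matter are the midpoints of the three edges. The three cells receive $0$, $1$ and $2$ of them if $d$ is even, and none if $d$ is odd. ∎

**3.2.3. The target numbers.** Let $l$ be the length of $Z$. Adding simple points, we may assume that $\rho l>h^0(\Omega^p(d))-\rho$. If $\rho l<h^0(\Omega^p(d))$, delete fewer than $\rho$ elements from the sets $S_{X,I}$ so that $\sum|S_{X,I}|=\rho l$. In either case, let $V$ be the span of the basis vectors which remain. It is enough to prove that $\operatorname{res}_{p,d}$ is injective on $V$.

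Choose integers
$$T_{X,I}\ge|S_{X,I}|,\qquad\sum T_{X,I}=\rho l,$$
such that, for each $X$, the numbers $T_{X,I}-|S_{X,I}|$ differ from each other by at most $1$. If $n=2$, Lemma 3.2.2 allows us to make the deletion and this choice so that $T_{X,I}$ does not depend on $I$.

We want the pair $(X,I)$ to receive exactly $T_{X,I}$ conditions. A whole fat point gives the same number of conditions to every $I$, so the differences have to be carried across the walls.

**Lemma 3.2.4.** *For a suitable choice of the $\sigma_s$, there are real numbers $\lambda_X(I)$ and, for each wall between cells $X$ and $X'$, integers $f_{XX'}(I)=-f_{X'X}(I')$ of size $O(d^{n-2})$, with the following properties.*

(a) *The number $T_{X,I}-\sum_{X'}f_{XX'}(I)$ does not depend on $I$.*

(b) *On each wall the numbers $\delta(I)=\lambda_X(I)-\lambda_{X'}(I')$ are distinct, and $f_{XX'}(I)$ is a non-increasing function of $\delta(I)$.*

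(c) *For each wall and each $I$ there is a linear form $g_I$ on $E$ as follows. In the frame of $X$, it is $\pm$ the coordinate $I$ plus a combination of coordinates with larger $\lambda_X$. In the frame of $X'$, it is $\pm$ the coordinate $I'$ plus a combination of coordinates with larger $\lambda_{X'}$.*

*If $n=2$, all the $f_{XX'}$ are zero.*

**Proof.** For $i\ne j$, let $[i-j]\in\{1,\dots,n\}$ be the residue of $i-j$ modulo $n+1$. The matrix with zero diagonal and with $(j,i)$ entry $[i-j]-\frac{n+1}2$ is antisymmetric. Let $(\nu_{ji})$ be an antisymmetric real matrix close to it, whose entries above the diagonal are linearly independent over $\mathbb Q$. Then $\nu_{ji}$ increases as $i$ runs cyclically through $j+1,j+2,\dots,j-1$. Set
$$\lambda_{(1,j)}(I)=\sum_{i\in I}\nu_{ji}.$$

Consider the side wall between $(1,j)$ and $(1,j')$. Its function $\delta=\delta_{jj'}$ is obtained by adding the numbers $\nu_{ji}-\nu_{j'i}$ for $i\in I\setminus\{j'\}$, and $2\nu_{jj'}$ if $j'\in I$. So its values are distinct.

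On $U$ we have, with indices read cyclically,
$$\zeta_{j'}+\zeta_{j'+1}+\dots+\zeta_{j-1}=-(\zeta_j+\zeta_{j+1}+\dots+\zeta_{j'-1}).$$
Let $g_I$ be $\bigwedge_{i\in I}\zeta_i$, with the factor $\zeta_{j'}$, if present, replaced by this form. Then $g_I$ satisfies (c). On a radial wall the two frames coincide, and (c) is trivial. For $n=2$ this completes the proof.

Now let $n\ge3$. Put $\nu_i=\sum_j\nu_{ji}$ and $y_{ji}=(n+2)\nu_{ji}-\nu_i+\nu_j$. The matrix $y$ is antisymmetric, and summing over the side walls gives
$$\sum_{j'\ne j}\delta_{jj'}(I)=\sum_{i\in I}y_{ji}-p\,\nu_j.\tag{3}$$

Let $x^s$ be the antisymmetric matrix with $x^s_{ji}=\frac12$ for $i\prec_sj$. These matrices add up to zero. Their differences span all the antisymmetric matrices, as one sees from pairs of orders which differ by an adjacent transposition. By choosing the $\sigma_s$, we can make the $\tau_s$ any positive numbers with the prescribed sum. So, for a small constant $\beta>0$, we can arrange that
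$$\sum_s\tau_sx^s=-\beta y.$$

On each side wall, let $f_{jj'}(I)=-f_{j'j}(I')$ be an integer nearest to $-\beta d^{n-2}\delta_{jj'}(I)$. By Lemma 3.2.2 and (3), the integers
$$\sum_sT_{(s,j),I}-\sum_{j'}f_{jj'}(I)$$
depend on $I$ only up to $O(d^{n-3})$. Their sum over all $j$ and $I$ is $\rho l$. Hence they can be written as $l_j+\epsilon_{j,I}$, with integers $l_j$ of sum $l$ and integers $\epsilon_{j,I}=O(d^{n-3})$ of sum zero.

Consider the graph whose vertices are the pairs $(j,I)$ and whose edges are the matchings across the side walls. It is connected. Indeed, going from $j$ to $j'$, then to $j''$ and back to $j$, acts on $I$ by the transposition $(j'\,j'')$. So we can remove the $\epsilon_{j,I}$ by changing the $f_{jj'}(I)$ by $O(d^{n-3})$ along a spanning tree. On each wall the values of $f_{jj'}$ were separated by gaps of order $d^{n-2}$, so (b) still holds.

Finally, consider the radial walls. For each $j$ fix an index set $I_0$, and put
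$$f_{(s+1,j)(s,j)}(I)=\sum_{s'>s}\big(T_{(s',j),I}-T_{(s',j),I_0}\big).$$
These integers are $O(d^{n-2})$, and (a) now holds for all cells. Since the radial walls form chains, we can choose $\lambda_{(2,j)},\lambda_{(3,j)},\dots$ in turn so that (b) holds on them. ∎

### 3.3 The degeneration and the end of the proof.

**3.3.1. Sharing a point along a wall.** For a wall between $X$ and $X'$, write
$$\psi_{X'}-\psi_X=\xi-\theta,$$
where $\xi$ is a primitive integral affine function and $\theta\in(0,1)$ is irrational. Then $\xi\le0$ on $X$ and $\xi\ge1$ on $X'$. Choose monomial coordinates $(u,\eta)$ on the torus in which, up to a fixed monomial, $x^\alpha$ is $u^{\xi(\alpha)}$ times a monomial in $\eta$.

Let $\varepsilon>0$ be small, and put $\theta_I=\theta+\varepsilon\delta(I)$. To share a fat point of multiplicity $b$, we choose a point $\eta_0$ and a number $\kappa\in(0,1)$ with $\kappa\ell-\theta_I\notin\mathbb Z$ for all $I$ and $1\le\ell\le b$.

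The pair $(X,I)$ then receives the piece $\Sigma(b,\kappa,\theta_I)$, and $(X',I')$ receives the complementary piece. Explicitly, take $J$ of level $\ell$ and set $e=\lceil\kappa\ell-\theta_I\rceil$. The derivative $\partial_\eta^J$ of the coefficient of $u^\xi$ is required to vanish at $\eta_0$:

- in $V(S_{X,I})$, for $-e<\xi\le0$;
- in $V(S_{X',I'})$, for $1\le\xi\le\ell-e$.

For fixed $\xi$, these are the conditions of a fat point of multiplicity at most $b$ in the $n-1$ variables $\eta$.

**Lemma 3.3.2.** *Let $\varepsilon$ be sufficiently small. Suppose that each fat point of $Z$ is either shared along a wall, or given to one cell $X$, that is, to all the pairs $(X,I)$ at one point of the torus. Suppose that, for all $X$ and $I$, no non-zero element of $V(S_{X,I})$ satisfies the conditions received. Then $\operatorname{res}_{p,d}$ is injective on $V$ for general $Z$.*

**Proof.** Write a non-zero $F\in V\otimes\mathbb K$ as
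$$F=\sum_{X=(s,j)}\ \sum_I\ \sum_{\alpha\in S_{X,I}}a_{\alpha,I}\,t^{\psi_X(\alpha)+\varepsilon\lambda_X(I)}\,x^\alpha u_{j,I},$$
normalized so that $\min\operatorname{val}a_{\alpha,I}=0$. The residues of the $a_{\alpha,I}$ define elements $F_{X,I}\in V(S_{X,I})$ which are not all zero. We place the fat points so that, if $F$ vanishes on them, each $F_{X,I}$ satisfies the conditions received.

For an affine function $\psi$ and a point $P$ of the torus, let $t^{-\psi}P$ be the $\mathbb K$-point at which $x^\alpha$ has the value $t^{-\psi(\alpha)}P^\alpha$.

A fat point given to $X$ at $P$ is placed at $t^{-\psi_X}P$. Take the coordinate $I$ of $F$ in the frame of $X$, rescale the variables by $t^{-\psi_X}$, and divide by $t^{\varepsilon\lambda_X(I)}$. For $\varepsilon$ small, the terms from the other cells have positive valuation, since $\psi_X$ is not maximal there. So the result reduces to $F_{X,I}$, which therefore vanishes on the fat point.

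A fat point shared between $X$ and $X'$ is placed at $t^{-\psi}(1,\eta_0)$, where $\psi=\kappa\psi_X+(1-\kappa)\psi_{X'}$. Rescale the variables in $g_I(F)$ by $t^{-\psi}$, and multiply by $t^{\kappa\theta-\varepsilon\lambda_{X'}(I')}$. For $J$ of level $\ell$, let $c_\xi$ be the derivative $\partial^J_\eta$ at $\eta_0$ of the coefficient of $u^\xi$. Since $F$ vanishes on the fat point, $\sum P(\xi)c_\xi=0$ whenever $\deg P<\ell$.

Let $\omega$ be the function of Lemma 2.7 for $\kappa$ and $\theta_I$. We have
$$\psi_X-\psi+\kappa\theta=\theta-(1-\kappa)\xi,\qquad\psi_{X'}-\psi+\kappa\theta=\kappa\xi.$$
So the terms of $c_\xi$ which come from $(X,I)$ or from $(X',I')$ carry the factor $\pm t^{\omega(\xi)}$. The other terms from $X$ and $X'$ carry higher powers of $t$, by Lemma 3.2.4(c). So do the terms from all other cells, when $\varepsilon$ is small independently of $\kappa$. Lemma 2.7 now gives the conditions listed in 3.3.1. ∎

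**Proof of Proposition 3.1.1.** We first distribute $Z$ so that each $(X,I)$ receives exactly $T_{X,I}$ conditions.

Fix a wall between $X$ and $X'$, and number the index sets so that $\delta(I_1)<\dots<\delta(I_\rho)$. Let $1\le h<\rho$. Take a point of multiplicity $b$ and a level $\ell_0\in[1,b]$, and share the point with a parameter $\kappa$ such that
$$\theta_{I_h}<\kappa\ell_0<\theta_{I_{h+1}}.$$
For $\ell\ne\ell_0$, the number $\kappa\ell-\theta_I$ tends to the irrational number $\theta(\ell-\ell_0)/\ell_0$ as $\varepsilon\to0$. So for small $\varepsilon$ its ceiling depends neither on $I$ nor on $\varepsilon$. For $\ell=\ell_0$ the ceiling is $1$ for $I_1,\dots,I_h$ and $0$ for the other index sets. Thus this point gives exactly $\pi(b-\ell_0)$ more conditions to $(X,I_1),\dots,(X,I_h)$ than to the other pairs $(X,I)$.

We use such points to realize the difference
$$f_{XX'}(I_h)-f_{XX'}(I_{h+1}),$$
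which is non-negative by Lemma 3.2.4(b). Let $D>0$ be the part of it still missing. Take any unused point, and choose the smallest $\ell_0$ with $\pi(b-\ell_0)\le D$.

If $\ell_0>1$, then $D<m^{n-2}$, and $\pi(b-\ell_0)\ge D/(n-1)$ by (1). This happens $O(\log2m)$ times. The points with $\ell_0=1$ satisfy $\sum b^{n-2}=O(d^{n-2})$. After doing this for all walls and all $h$, the points used satisfy
$$\sum b^{n-1}=O\big(md^{n-2}+m^{n-1}\log2m\big)=O(d^{n-1}/C).\tag{4}$$
In particular, for $C$ large they form a small part of $Z$.

By Lemma 3.2.4(a), the number of conditions still missing at $(X,I)$ does not depend on $I$. It is at least a positive constant times $d^n$, and its sum over $X$ is the length of the unused points. Distribute these points by Lemma 2.8, along a spanning tree of walls. For small $\varepsilon$, the pieces which arise here do not depend on $I$. Now each $(X,I)$ receives $T_{X,I}$ conditions, and (4) holds for the set of all shared points.

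Fix $(X,I)$. We claim that, for general points $\eta_0$, the conditions coming from shared points are independent on $V(S_{X,I})$.

The conditions coming from a wall involve only the $m$ layers $\xi=\text{constant}$ of $X$ nearest to it. Use a point in the relative interior of the corresponding facet. Near it, $S_{X,I}$ contains in each of these layers an $(n-1)$-dimensional cube of side $cd$, for a constant $c>0$. We can take these cubes disjoint from the layers attached to the other walls. On the union of all these cubes the matrix of the conditions is block diagonal. Each block is surjective by (4) and Lemma 2.2(ii), when $C$ is large. This proves the claim.

Let $V_{X,I}\subset V(S_{X,I})$ be the subspace satisfying these conditions. It is a space of polynomials of degree at most $d$, of dimension at least $\gamma d^n$ for some $\gamma=\gamma(n)>0$. Since $T_{X,I}\ge|S_{X,I}|$, the whole fat points given to $X$ have length at least $\dim V_{X,I}$. By Theorem 1.2 they are injective on $V_{X,I}$.

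A general choice of the points works for all pairs $(X,I)$ at once, and Lemma 3.3.2 applies. ∎

**Proof of Theorem 1.1.** Since $(v+1)^n\ge l$, we can choose the constant so that Proposition 3.1.1 applies in all degrees $d\ge v-1$. The case $p=0$ gives $(I_Z)_{v-1}=0$ and $H^1(\mathcal I_Z(v))=0$. So $I_Z$ is $(v+1)$-regular, and $\operatorname{Tor}_p(I_Z,K)$ lives in degrees $v+p$ and $v+p+1$.

Let $1\le p\le n$. Tensor the exact sequence
$$0\to\Omega^p(p)\to\mathcal O^{\binom{n+1}p}\to\Omega^{p-1}(p)\to0$$
with $\mathcal I_Z(v)$, and compare its cohomology with the Koszul complex of $I_Z$ in degree $v+p$. Since $H^1(\Omega^p(v+p))=0$, we obtain
$$\operatorname{Tor}_p(I_Z,K)_{v+p}=H^0(\Omega^p(v+p)\otimes\mathcal I_Z)=\ker\operatorname{res}_{p,v+p},$$
$$\operatorname{Tor}_{p-1}(I_Z,K)_{v+p}=H^1(\Omega^p(v+p)\otimes\mathcal I_Z)=\operatorname{coker}\operatorname{res}_{p,v+p}.$$
The first line also holds for $p=0$.

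By Bott's formula, $\chi_p$ is the dimension of the source of $\operatorname{res}_{p,v+p}$ minus the dimension of its target. This map has maximal rank. Hence its kernel has dimension $\max\{0,\chi_p\}$ and its cokernel has dimension $\max\{0,-\chi_p\}$. ∎

**Remark 3.3.3.** For $m=1$, Theorem 1.2 and Lemma 2.7 are trivial in every characteristic. So Section 3 also gives a proof of the theorem of [H-S] over any algebraically closed field.
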